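\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Creg}{\mathcal{C}_{\mathrm{reg}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\renewcommand{\Re}{\mathrm{Re}\,}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Complete Calabi-Yau metrics and K-stability at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth quasi-projective variety with trivial canonical bundle and K-polystable cone at infinity carries a complete Ricci-flat K\"ahler metric in every ample class, with the given cone as its tangent cone at infinity. The cone may have arbitrary log terminal singularities and an irrational Reeb field. This establishes the generalization of the Tian-Yau theorem conjectured by Sun-Zhang~\cite{SZ23}. It gives complete Calabi-Yau metrics on complements of singular divisors, on all projective crepant resolutions of toric cones, and on $\C^n$.
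\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth quasi-projective variety of dimension $n\geq 2$, with a nowhere vanishing algebraic volume form $\Omega_X$. A problem going back to Yau and to Tian-Yau~\cite{TY91} is to decide when $X$ admits a complete Ricci-flat K\"ahler metric. For K\"ahler-Einstein metrics on Fano manifolds the corresponding question is answered by K-stability. This is the theorem of Chen-Donaldson-Sun~\cite{CDS15}, and its equivariant form due to Datar-Sz\'ekelyhidi~\cite{DaS16} turned K-stability into a way of finding new metrics. Collins-Sz\'ekelyhidi~\cite{CoS19} adapted the method of \cite{DaS16} to Ricci-flat cones with an isolated singularity, and Li~\cite{Li21} treated arbitrary cones. In this paper we pass from cones to complete manifolds.

\begin{thm}\label{thm:main}
Suppose that $X$ has a K-polystable cone at infinity $\cC$. Then every ample class on $X$ contains a complete Ricci-flat K\"ahler metric $\omega$ with Euclidean volume growth. The tangent cone at infinity of $\omega$ is unique, and it is the metric completion of the Ricci-flat cone metric on the regular part of $\cC$. In addition every nonzero regular function $f$ on $X$ satisfies
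\begin{equation}\label{eq:growth}
\lim_{R\to\infty}\frac{\log \sup_{B_\omega(o,R)}|f|}{\log R}=\deg f .
\end{equation}
\end{thm}

Here having the cone at infinity $\cC$ means that $X$ is projective and birational over an affine variety, whose coordinate ring has a degree function with associated graded ring $\cO(\cC)$; see Definition~\ref{defn:infinity}. Thus $X$ can be a smoothing of $\cC$, a crepant resolution, or a crepant resolution of a partial smoothing. An ample class is a positive combination of first Chern classes of ample line bundles. If $X$ is affine then the zero class is ample, and in this case the theorem was conjectured by Sun-Zhang~\cite[Section 6]{SZ23}.

When $\cC$ has an isolated singularity the result is known, through work of Tian-Yau~\cite{TY91}, van Coevering~\cite{vC10}, Goto~\cite{Go12} and others, culminating in the classification of Conlon-Hein~\cite{CH13, CH24}. For singular links there are constructions in a number of special geometries. These include the resolutions of Joyce~\cite{Jo01} and Conlon-Degeratu-Rochon~\cite{CDR19}, the metrics on $\C^n$ of Li~\cite{Li19}, Conlon-Rochon~\cite{CR21} and Sz\'ekelyhidi~\cite{Sz19}, and the metrics on symmetric spaces of Biquard-Delcroix~\cite{BD19}. They rest on gluing known models along the singular set, and so they require a precise description of the cone metric there. No such description is available for a general cone. To our knowledge Theorem~\ref{thm:main} is the first existence result that makes no assumption on the singular set.

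The hypothesis is expected to be necessary. An exact Calabi-Yau metric of Euclidean volume growth determines a degeneration to its tangent cone in two steps, by Donaldson-Sun~\cite{DS17}. Sun-Zhang~\cite{SZ23} proved that the second step is trivial when the link is smooth, and they conjectured that this is always so. We do not address this converse. Nor do we prove uniqueness, or a rate of convergence to the cone.

Our method is to work inwards from infinity. At a very large scale $X$ is close to $\cC$, and by solving a twisted K\"ahler-Einstein equation we obtain a metric whose potential is close to the potential $r^2$ of the cone. We then show that this closeness persists at smaller and smaller scales, provided that at each step we subtract a pluriharmonic function and apply a small automorphism of $\cC$. Iterations of this kind originate with Caffarelli~\cite{Ca90}, and they were used near singular Calabi-Yau cones by Sz\'ekelyhidi~\cite{Sz20} and Chiu-Sz\'ekelyhidi~\cite{ChS23} to study metrics that are already given.

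There are two difficulties in using the iteration to construct a metric. The first is that we start with no control of distances near the singular set, so Cheeger-Colding theory is not available. We replace it with a maximum principle that depends only on the volume form. The second is that we have no rate for the errors, so the product of the automorphisms may diverge, and we could end up with a metric on a degeneration of $X$. We prevent this by a degree argument, which selects the automorphism at the outermost scale so that the one at the innermost scale is unitary.

The paper is arranged as follows. Section~\ref{sec:cones} contains the definitions and states the estimates that we need. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and examples are given in Section~\ref{sec:examples}. The estimates near the singular set are proved in Section~\ref{sec:uniform}, and harmonic functions on the cone are studied in Section~\ref{sec:harmonic}.

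\section{Calabi-Yau cones and their deformations}\label{sec:cones}
By a Fano cone we mean a normal affine variety $\cC$ of dimension $n$ with the following structure. Its coordinate ring is graded by non-negative real numbers, with only the constants in degree zero. It has log terminal singularities, and its smooth locus carries a nowhere vanishing $n$-form $\Omega$, homogeneous of degree $n$. We write $\Creg$ for the smooth locus with the vertex removed, and $\mu=(\sqrt{-1})^{n^2}\Omega\wedge\overline\Omega$. The grading defines dilations $\sigma_t$, which act by $t^d$ in degree $d$. It also defines rotations, acting by $e^{\sqrt{-1}td}$, whose closure is a compact torus $T$. K-polystability, for which see \cite{CoS19, Li21}, will be used only through the following result.

\begin{thm}[\cite{CoS19, Li21, Ng23}]\label{thm:cone}
If $\cC$ is K-polystable, then there is a $T$-invariant function $r\geq 0$ with $r\circ\sigma_t=tr$, such that $\log r$ is plurisubharmonic and locally bounded away from the vertex, and $\omega_\cC=\ddbar r^2$ is a smooth K\"ahler form on $\Creg$ with $\omega_\cC^n=\mu$.
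\end{thm}

The function $r$ is continuous; see Remark~\ref{rem:continuous}.

\begin{defn}\label{defn:infinity}
We say that $X$ has the cone at infinity $\cC$ if the following hold.
\begin{enumerate}
\item There is a function $\deg:\cO(X)\setminus\{0\}\to[0,\infty)$, such that $-\deg$ is a valuation, the functions of degree at most $d$ form a finite dimensional space for each $d$, and the associated graded ring is isomorphic to the graded ring $\cO(\cC)$.
\item The natural map $\pi:X\to X_0=\mathrm{Spec}\,\cO(X)$ is projective and birational.
\end{enumerate}
\end{defn}

From now on we fix such $X$ and $\cC$, with $r$ as in Theorem~\ref{thm:cone}. The variety $X_0$ is normal. Since $\Omega_X$ has no zeros, $\pi$ is an isomorphism over its smooth locus.

Let $K$ be the identity component of the group of automorphisms of $\cC$ that preserve the grading, $r$ and $\Omega$. Choose $d_0$ so that the homogeneous functions with degrees in $(0,d_0]$ generate $\cO(\cC)$. Let $z_1,\ldots,z_N$ be a homogeneous basis of their span, orthonormal in $L^2(\{r<1\},\mu)$, with degrees $w_1,\ldots,w_N$. This embeds $\cC$ in $\C^N$, and $K$ as a closed subgroup of $U(N)$. We write $G=K^{\C}$, and $\mathfrak p=\sqrt{-1}\,\mathrm{Lie}(K)$ with the Hilbert-Schmidt norm. The group $G$ preserves $\cC$ and $\Omega$, and commutes with the $\sigma_t$. Lifting the $z_k$ to $\cO(X)$ embeds $X_0$ in $\C^N$ too. A function of degree $d$ on $X$ is then represented by a polynomial of weighted degree $d$, and each homogeneous element of the ideal of $\cC$ is the top degree part of an element of the ideal of $X_0$.

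We extend $r$ to a continuous function on $\C^N$, positive away from the origin, with $r\circ\sigma_t=tr$. We will write
\[ B_\rho=\{r<\rho\},\quad \ell=\log(1+|z|^2),\quad \omega_E=\ddbar|z|^2,\quad \omega_{FS}=\ddbar\ell. \]
The extension of $r$ need not be plurisubharmonic (psh). However every psh function on $\cC$ has a psh extension to $\C^N$, see \cite{CGZ13}. So by convolution and Dini's theorem, a continuous psh function on $\cC$ is a locally uniform limit of smooth psh functions on $\C^N$. An example is $\rho^2\chi(r/\rho)$, where
\[ \chi(t)=t^2 \text{ for } t\leq 1,\qquad \chi(t)=1+2\log t\text{ for }t\geq1. \]
This equals $r^2$ on $B_\rho$, and is smaller than $r^2$ when $r>\rho$.

Next we represent the given ample class. Embed $X$ in a product of $\mathbf P^N$ with other projective spaces, and resolve the singularities of the closure by blowups away from $X$. We obtain a smooth compactification $\overline X$, on which $\pi$ extends to a morphism to $\mathbf P^N$ and our class extends to an ample class. Let $\beta$ be a K\"ahler form on $\overline X$ in this class, which is a positive combination of Fubini-Study forms. Every line bundle on $X$ has a nonzero section, because $\pi$ is birational and $X_0$ is affine. Multiplying the sections that define the Fubini-Study forms by sections of the dual bundles, we get nonzero $f_{kl}\in\cO(X)$ and $a_k>0$ such that
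\[ b=\sum_k a_k\log\sum_l|f_{kl}|^2 \]
satisfies $\ddbar b\geq\beta$ on $X$, with equality wherever $b$ is finite.

For $s\geq1$ and $g\in G$ we define
\[ \iota=\sigma_{1/s}\circ g\circ\pi:X\to\C^N,\qquad Y=\iota(X),\qquad \Omega_Y=s^{-n}\Omega_X, \]
and we let $\mu_Y$ be the volume form of $\Omega_Y$. Functions and forms on $\C^N$ are pulled back by $\iota$ without comment, and a function on $Y\cap U$ means a function on $\iota^{-1}(U)$. We also allow $Y=\cC$ where this is stated, in which case we work on $\Creg$ and omit all terms containing $\beta$.

Write $|g|=\max(\Vert g\Vert,\Vert g^{-1}\Vert)$. We call $(s,g)$ \emph{admissible} if $|g|\leq s^a$. Here $a\in(0,\min w_k)$ is small enough for the following lemma to hold, with part (3) applied to the functions $f_{kl}$.

\begin{lem}\label{lem:convergence}
Let $(s_j,g_j)$ be admissible, with $s_j\to\infty$. If $a$ is sufficiently small, and $\Omega_X$ is multiplied by a suitable constant, then we have the following.
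\begin{enumerate}
\item $Y_j\to\cC$ as closed sets. Near each point of $\Creg$ the $Y_j$ are single holomorphic graphs, converging to $\cC$.
\item For each multi-index $I$ of length $n$, the function $dz_I/\Omega_{Y_j}$ is given by a polynomial of bounded degree, which converges to a polynomial representing $dz_I/\Omega$. In particular $\Omega_{Y_j}\to\Omega$ on $\Creg$.
\item For each $f$ in a given finite subset of $\cO(X)\setminus\{0\}$ there are $c_j>0$, with $|\log c_j|\leq C(1+\log|g_j|)$, such that a subsequence of $c_js_j^{-\deg f}f$ converges to a nonzero polynomial function on $\cC$.
\end{enumerate}
\end{lem}
\begin{proof}
If $P$ has weighted degree at most $d$, and $P_d$ is its part of degree $d$, then
\begin{equation}\label{eq:top}
s^{-d}P\circ\pi=\big(P_d\circ g^{-1}+O(|g|^ms^{-\kappa}\Vert P\Vert)\big)\circ\iota .
\end{equation}
The error is a polynomial of lower degree, and $m,\kappa>0$ depend only on $d$. The ideal of $\cC$ is $G$-invariant. So for a homogeneous generator $P_0$ of this ideal, we can apply \eqref{eq:top} to an equation of $X_0$ with top part $P_0\circ g_j$. For small $a$ we find that $P_0+o(1)$ vanishes on $Y_j$. Hence all limit points of the $Y_j$ lie in $\cC$. Near a point of $\Creg$ the variety $Y_j$ is contained in a graph of dimension $n$ converging to $\cC$, so there it is either empty or the whole graph.

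To see that it is not empty, note that the images $y_j$ of a fixed point of $X$ tend to the origin. Take a linear subspace of codimension $n-1$ that misses the singular set of $\cC$ on some sphere about the origin. Its translate through $y_j$ meets $Y_j$ in a set of positive dimension, which must reach the sphere. So the $Y_j$ accumulate at a point of $\Creg$. Since $\Creg$ is connected, (1) follows. Part (3) follows from \eqref{eq:top} and the equations of $Y_j$ just found, because the norm of $P_d\circ g^{-1}$ in $\cO(\cC)$ changes with $g$ by at most a power of $|g|$.

For (2), first take $g=1$. Let $J_I=\pi^*dz_I/\Omega_X\in\cO(X)$, let $w_I=\sum_{k\in I}w_k$, and let $e=\max_I(\deg J_I-w_I)$. By \eqref{eq:top} the functions $\iota^*dz_I/(s^e\Omega_X)$ converge to polynomials that do not all vanish on $\cC$. By (1) and Hurwitz's theorem, $s^e\Omega_X$ then converges to a nowhere vanishing form of degree $-e$ on $\Creg$. Its ratio with $\Omega$ is a unit of $\cO(\cC)$, hence constant. So $e=-n$, and after scaling $\Omega_X$ the part of $J_I$ of degree $w_I-n$ is $dz_I/\Omega$. For general $g$ we apply \eqref{eq:top} to $\pi^*g^*dz_I/\Omega_X$, whose top part is $(dz_I/\Omega)\circ g$ since $g$ fixes $\Omega$.
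\end{proof}

By part (3), after passing to a subsequence there is a dense Zariski open set $\cC^\circ=\cC\setminus\{h=0\}\subset\Creg$ on which
\begin{equation}\label{eq:bsmall}
s_j^{-2}b\to0\quad\text{locally uniformly.}
\end{equation}
Convergence on $\Creg$ always refers to the graphs in part (1).

\subsection*{Estimates near the singular set}
In the next two propositions $(s,g)$ is admissible, $s$ is sufficiently large, and the constants are independent of $(s,g)$. The proofs are in Section~\ref{sec:uniform}. Throughout, $\Delta_\omega=\tr_\omega\ddbar$.

\begin{prop}\label{prop:max}
Let $Q_0$ be a compact subset of a bounded open set $U\subset\C^N$, and let $h$ be a polynomial that is not identically zero on $\cC$. There is a compact set $Q\subset U\setminus\{h=0\}$ such that every continuous $\phi$ on $Y\cap U$ with $s^{-2}\beta+\ddbar\phi\geq0$ satisfies
\[ \sup_{Y\cap Q_0}\phi\leq\sup_{Y\cap Q}\phi+Cs^{-2}\log s. \]
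\end{prop}

\begin{prop}\label{prop:ABP}
Let $U$ and $h$ be as above, and let $\Lambda>0$. There are $\gamma,C>0$ such that the following hold, also for $Y=\cC$.
\begin{enumerate}
\item $\mu_Y(U\cap\{|h|<t\})\leq Ct^\gamma$ for all $t>0$.
\item For each Borel set $E\subset Y\cap U$ there is a continuous psh function $w$ on $\C^N$ with $0\leq w\leq C\mu_Y(E)^\gamma(1+\ell)$, and $(\ddbar w)^n\geq\mu_Y$ on $E$.
\item Let $\omega$ be a K\"ahler form on $Y\cap U$ with $\omega^n\leq\Lambda\mu_Y$. Let $v$ be smooth and bounded above, with $\Delta_\omega v\geq-1$, and with $v\leq0$ outside a compact subset of $U$. Then $v\leq C\mu_Y(\{v>0\})^\gamma$.
\end{enumerate}
\end{prop}

We draw two consequences. We will use the theorem of Wang~\cite{Wa12} that a continuous psh function with bounded Laplacian, whose Monge-Amp\`ere measure has positive H\"older continuous density, satisfies interior $C^{2,\alpha}$ estimates.

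\begin{lem}\label{lem:limit}
Let $(s_j,g_j)$ be admissible with $s_j\to\infty$, and let $U$ be bounded and open. Let $\phi_j$ be smooth and uniformly bounded on $Y_j\cap U$, and suppose that $\omega_j=s_j^{-2}\beta+\ddbar\phi_j$ is K\"ahler, with $\tr_{\omega_j}\omega_E\leq\Lambda$ and $\omega_j^n\leq\Lambda\mu_{Y_j}$. Then along a subsequence $\phi_j\to\phi$ locally uniformly on $\cC^\circ\cap U$, and $\omega_j^n\to(\ddbar\phi)^n$ there. The limit extends to a psh function on $\Creg\cap U$ with locally bounded Laplacian, and $\ddbar\phi\geq\Lambda^{-1}\omega_E$. For continuous $\psi$ on $\C^N$ we have the following.
\begin{enumerate}
\item If $\phi\leq\psi$, then $\phi_j\leq\psi+o(1)$ on compact subsets of $U$.
\item If $\psi$ is psh on $\cC$, if $\phi\geq\psi$, and if $\phi_j\geq\psi$ outside a fixed compact subset of $U$, then $\phi_j\geq\psi-o(1)$ on $Y_j\cap U$.
\end{enumerate}
\end{lem}
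\begin{proof}
Over compact subsets of $\Creg\cap U$ the two bounds give $\Lambda^{-1}\omega_E\leq\omega_j\leq C\omega_E$. Over $\cC^\circ$ the function $\phi_j+s_j^{-2}b$ is a potential for $\omega_j$, so the first statements follow from \eqref{eq:bsmall}. For (1), apply Proposition~\ref{prop:max} on small balls on which $\psi$ is almost constant.

For (2), fix $\eta>0$ and a smooth psh function $\psi'$ on $\C^N$, with $|\psi'-\psi|<\eta$ on $Y_j\cap U$ for large $j$. The function $v_j=\psi'-\phi_j-2\eta$ satisfies $\Delta_{\omega_j}v_j\geq-n$, and it is negative outside a fixed compact subset of $U$. It is also negative over any given compact subset of $\cC^\circ\cap U$ for large $j$. So $\mu_{Y_j}(\{v_j>0\})\to0$ by Proposition~\ref{prop:ABP}(1), and $v_j\leq o(1)$ by Proposition~\ref{prop:ABP}(3).
\end{proof}

The second consequence plays the role of the non-concentration estimates in \cite{Sz20, ChS23}.

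\begin{lem}\label{lem:nonconc}
There are $C,\gamma>0$ with the following property. Let $\epsilon,M>0$, and let either $Y=\cC$, or $(s,g)$ be admissible with $s$ large depending on $\epsilon$. Suppose that on $Y\cap B_1$ the form $\omega=s^{-2}\beta+\ddbar\phi$ is K\"ahler, $\omega^n\leq2\mu_Y$, and $|\phi-r^2|\leq\epsilon$. If $v$ is smooth, with $v\leq M$ and $\Delta_\omega v\geq-M$, then
\[ \sup_{Y\cap B_{1/2}}v\leq CM\big(\epsilon+\mu_Y(\{v>0\})^\gamma\big). \]
\end{lem}
\begin{proof}
Choose a smooth psh function $\psi$ on $\C^N$ within $\epsilon$ of $\frac14\chi(2r)$ on $Y\cap B_1$. Then $H=\phi-\psi+2\epsilon$ is non-negative, $H\leq4\epsilon$ on $B_{1/2}$, and $\Delta_\omega H\leq n$. Since $\frac14\chi(2)<\frac35$, we also have $H\geq\frac13$ when $r$ is close to $1$. Now apply Proposition~\ref{prop:ABP}(3) to $(v-3MH)/((3n+1)M)$.
\end{proof}

\subsection*{Harmonic functions}
Let $W\in\mathfrak p$, viewed as the real vector field generating $e^{tW}$. Since $\log r$ is psh and $K$-invariant on $\cC$, the function $\log r(e^{tW}x)$ is convex in $t$. Its slopes are $O(|W|)$, because $r$ is comparable to $\sum|z_k|^{1/w_k}$. It follows that on $\cC$
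\begin{equation}\label{eq:gauge}
|r^2\circ e^W-r^2|\leq C|W|r^2\quad\text{for }|W|\leq1.
\end{equation}
The function $r^2\circ e^W$ solves the same Monge-Amp\`ere equation as $r^2$. So $W(r^2)$ is harmonic on $\Creg$, and bounded on $B_1$. It determines $W$, which is a multiple of its gradient.

Let $\mathcal H$ be the finite dimensional space of functions $\Re P+W(r^2)$ on $\Creg$, where $W\in\mathfrak p$ and $P$ is a polynomial of weighted degree at most $2$. We choose the representing pair $(P,W)$ linearly. The following is proved in Section~\ref{sec:harmonic}.

\begin{prop}\label{prop:harmonic}
Let $\Pi_0$ be the orthogonal projection from $L^2(\cC\cap B_1,\mu)$ to $\mathcal H$. Then
\[ \lim_{\rho\to0}\rho^{-2}\sup_{\Creg\cap B_\rho}|v-\Pi_0v|=0, \]
uniformly over all harmonic functions $v$ on $\Creg\cap B_1$ with $|v|\leq1$.
\end{prop}

Fix $\lambda\in(0,\frac18)$ such that $|v-\Pi_0v|\leq\lambda^2/16$ on $B_{6\lambda}$ for all such $v$. Let $e_k$ be an orthonormal basis of $\mathcal H$. Choose continuous functions $\tau_k$ with compact support in $B_1\subset\C^N$, and for any $(s,g)$, or for $Y=\cC$, define
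\[ \Pi_Yv=\sum_k\Big(\int_Yv\,\tau_k\,d\mu_Y\Big)e_k\in\mathcal H. \]
We take the $\tau_k$ so close to the $e_k$ in $L^1(\cC\cap B_1,\mu)$ that
\begin{equation}\label{eq:linear}
\sup_{\Creg\cap B_{6\lambda}}|v-\Pi_\cC v|\leq\lambda^2/8\quad\text{for all harmonic $v$ with }|v|\leq1.
\end{equation}

\section{Proof of the main result}\label{sec:proof}
We will work with triples $(s,g,\phi)$, where $\phi\in C^\infty(X)$ and $\omega=s^{-2}\beta+\ddbar\phi$ is K\"ahler. Such a triple describes the metric $s^2\omega\in[\beta]$ at the scale $s$.

\subsection{The outermost scale.}
We first construct metrics that are close to the cone at one large scale.

\begin{prop}\label{prop:outer}
There is a $\Lambda_0$ with the following property. Given $\eta\in(0,1)$, there is a smooth function $u$ on $\C^N$, constant near the origin, such that for all sufficiently large $s$ we have triples $(s,g,\phi_g)$, defined for $|g|\leq s^a$, with $\phi_g$ depending continuously on $g$ in the uniform norm. They satisfy $\Ric(\omega)\geq-\omega$ on $X$, and on $Y\cap B_1$ they satisfy
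\[ \omega^n=e^{\phi_g-u}\mu_Y,\qquad|\phi_g-r^2|\leq3\eta,\qquad|\phi_g-u|\leq3\eta,\qquad\tr_\omega\omega_E\leq\Lambda_0. \]
\end{prop}
\begin{proof}
For $R>2$ consider the function
\[ \Psi=r^2+\eta-(n+1)\log\Big(1-\frac{r^2}{R^2}\Big)+n\log\Big(1+\frac{n+1}{R^2}\Big). \]
On $\Creg\cap B_R$, with derivatives taken in the variable $r^2$, we have
\begin{equation}\label{eq:super}
(\ddbar\Psi)^n=(\Psi')^{n-1}(\Psi'+r^2\Psi'')\,\mu\leq e^{\Psi-r^2-\eta}\mu.
\end{equation}
Fix $R$ so that $\Psi\leq r^2+2\eta$ on $B_1$, and Euclidean balls $B_{R+3}\Subset U'\Subset U''$ centered at the origin. By Proposition~\ref{prop:ABP} there is a constant $M$ such that for each admissible $(s,g)$ with $s$ large we have a continuous psh function $w$ on $\C^N$ with
\[ 0\leq w\leq M(1+\ell),\qquad w\leq M\text{ on }U'',\qquad(\ddbar w)^n\geq\mu_Y\text{ on }Y\cap U''. \]

We choose a smooth psh function $u$ on $\C^N$, constant near the origin and equal to $m\ell-\mathrm{const}$ near infinity for an integer $m\geq1$, such that
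\begin{equation}\label{eq:u}
\begin{gathered}
u\geq r^2\text{ on }\cC\cap B_{R+2},\qquad u\leq r^2+\eta\text{ on }\cC\cap B_R,\\
u\geq M+\ell+\min(r,R+2)^2\text{ on }Y\setminus B_{R+1}\text{ for large }s.
\end{gathered}
\end{equation}
To do so, approximate $\max(r^2,A(r^2-R^2))$ from above on $\cC\cap\overline{U''}$, with $A$ large. Then take a regularized maximum with $\eta/2$ and with $m(\ell-c)$, where $\ell-c$ is negative on $\overline{U'}$ and positive on $\partial U''$. For large $m$ the last function dominates near $\partial U''$, and we use it alone outside $U''$. We also fix a smooth psh function $q$, which vanishes on $\overline{U'}$, is positive elsewhere, and equals $\ell-\mathrm{const}$ near infinity.

For a large integer $k$, depending on $s$ but not on $g$, consider the equation
\begin{equation}\label{eq:twisted}
(s^{-2}\beta+\ddbar\phi)^n=e^{\phi-u-2kq}\mu_Y,\qquad\phi-k\ell\in L^\infty(X).
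\end{equation}
This is an equation for $\phi-k\ell$ on $\overline X$, relative to the K\"ahler form $s^{-2}\beta+k\omega_{FS}$. For large $k$ the right hand side has the form $e^{\phi-k\ell}|\sigma|^2dV$, where $dV$ is a smooth volume form and $\sigma$ is a holomorphic section vanishing exactly on $\overline X\setminus X$. By Yau~\cite{Ya78} an equation of this form has a bounded solution that is smooth on $X$, with $\omega\leq C_s\beta$. By the comparison principle the solution $\phi=\phi_g$ is unique, and $|\phi_g-\phi_{g'}|$ is at most the supremum of the difference of the two pullbacks of $u+2kq$. This gives the continuity in $g$. Moreover
\[ \Ric(\omega)=-\omega+s^{-2}\beta+\ddbar(u+2kq)\geq-\omega. \]

The function $u+w-M$ is a subsolution of the Monge-Amp\`ere equation in \eqref{eq:twisted}. On $U''$ this holds by the choice of $w$. Outside $U''$ we have $q\geq c(1+\ell)$ for some $c>0$, so $s^{-2n}\beta^n\geq e^{w-2kq}\mu_Y$ once $k$ is large. For large $k$ the subsolution also lies below $\phi$ near infinity. The comparison principle then gives
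\begin{equation}\label{eq:crude}
\phi\geq u-M\quad\text{on }X.
\end{equation}

Let $t=\tr_\omega\omega_{FS}$. The Chern-Lu inequality gives $\Delta_\omega\log t\geq-1-2t$ where $t>0$, while $\Delta_\omega(\phi-\ell)\leq n-t$. So
\[ \Delta_\omega\big(\log t-3(\phi-\ell)\big)\geq t-3n-1. \]
From $\omega\leq C_s\beta$ and \eqref{eq:twisted} we get $\log t\leq(k+m')\ell+O(1)$, with $m'$ independent of $k$. For large $k$ the function $\log t-3(\phi-\ell)$ therefore attains its maximum on $X$, and
\begin{equation}\label{eq:CL}
\tr_\omega\omega_{FS}\leq(3n+1)\exp\big(3(\phi-\ell)-3\inf_X(\phi-\ell)\big).
\end{equation}

It remains to prove the estimates along a subsequence of any admissible sequence with $s_j\to\infty$. On a coordinate ball in $\cC^\circ\cap U'$ the potential $\widetilde\phi_j=\phi_j+s_j^{-2}b$ satisfies $(\ddbar\widetilde\phi_j)^n\geq ce^{\widetilde\phi_j}\omega_E^n$. So up to a constant it lies below the potential of the complex hyperbolic metric of the ball. By Proposition~\ref{prop:max} the $\phi_j$ are uniformly bounded above on $B_{R+2}$. In view of \eqref{eq:crude} and \eqref{eq:CL}, Lemma~\ref{lem:limit} applies on $B_{R+2}$. The limit $\phi$ is bounded and solves $(\ddbar\phi)^n=e^{\phi-u}\mu$, so it is smooth on $\Creg$. By \eqref{eq:u} and \eqref{eq:crude} we have $\phi_j\geq r^2$ and $\phi\geq r^2$ for $R+1<r<R+2$.

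By \eqref{eq:u} and \eqref{eq:super}, $r^2$ is a subsolution of the limit equation on $B_{R+2}$, and $\Psi$ is a supersolution on $B_R$. Apply the maximum principle on $\cC^\circ=\cC\setminus\{h=0\}$ to $r^2-\phi+\tau\log|h|$ and to $\phi-\Psi+\tau\log|h|$, and let $\tau\to0$. We get $\phi\geq r^2$ on $B_{R+2}$ and $\phi\leq\Psi$ on $B_R$. Lemma~\ref{lem:limit} now gives
\[ \phi_j\geq r^2-o(1)\text{ on }B_{R+2},\qquad\phi_j\leq r^2+2\eta+o(1)\text{ on }B_1. \]
This proves the bounds for $\phi_j-r^2$ and $\phi_j-u$. Together with \eqref{eq:u} and \eqref{eq:crude} it also gives a lower bound for $\inf_X(\phi_j-\ell)$ that is independent of $\eta$, since $r^2-\ell$ is bounded below on $\C^N$. A second application of \eqref{eq:CL} gives $\Lambda_0$.
\end{proof}

\subsection{Passing to a smaller scale.}
We begin with solutions on the cone itself.

\begin{lem}\label{lem:flat}
For each $\Lambda$ there is an $\epsilon_0>0$ with the following property. Suppose that $\phi$ is smooth on $\Creg\cap B_1$, with $(\ddbar\phi)^n=\mu$, $\ddbar\phi\geq\Lambda^{-1}\omega_E$ and $|\phi-r^2|\leq\epsilon\leq\epsilon_0$. Let $(P,W)$ represent $\Pi_\cC(\phi-r^2)$. Then
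\[ |\phi-\Re P-r^2\circ e^W|\leq\lambda^2\epsilon/4\quad\text{on }\Creg\cap B_{3\lambda}. \]
\end{lem}
\begin{proof}
Suppose that we have counterexamples $\phi_j$ with $\epsilon_j\to0$. By the interior estimates $\phi_j\to r^2$ smoothly on $\Creg\cap B_1$. So $v_j=(\phi_j-r^2)/\epsilon_j$ solves a linear equation whose coefficients converge to those of the Laplacian, and a subsequence converges locally uniformly to a harmonic function $v$ with $|v|\leq1$. By \eqref{eq:gauge} the functions
\[ v_j'=(\phi_j-\Re P_j-r^2\circ e^{W_j})/\epsilon_j \]
are uniformly bounded, and they converge pointwise to $v-\Pi_\cC v$. By \eqref{eq:linear}, the measure of $\{|v_j'|>\lambda^2/6\}\cap B_{6\lambda}$ tends to zero.

The metrics $\ddbar\phi_j$ and $\ddbar(r^2\circ e^{W_j})$ have the same volume form. So $v_j'$ is subharmonic for the second, and $-v'_j$ is subharmonic for the first. Both potentials converge uniformly to $r^2$. Dilating $B_{6\lambda}$ to $B_1$, and applying Lemma~\ref{lem:nonconc} to $\pm v_j'-\lambda^2/6$, we get $|v_j'|\leq\lambda^2/6+o(1)$ on $B_{3\lambda}$. This is a contradiction.
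\end{proof}

Let $\theta=a\log(1/\lambda)$. Given any triple $(s,g,\phi)$, admissible or not, let $(P,W)$ represent $\Pi_Y(\phi-r^2)$, and replace $W$ by $\theta W/|W|$ if $|W|>\theta$. We define the \emph{successor} of the triple to be
\[ (s',g',\phi')=\big(\lambda s,\ e^Wg,\ \lambda^{-2}(\phi-\Re P)\big). \]
It depends continuously on $(g,\phi)$, with the topology of locally uniform convergence for $\phi$. We have $\iota'=\sigma_{1/\lambda}e^W\iota$, $\omega'=\lambda^{-2}\omega$ and $\mu_{Y'}=\lambda^{-2n}\mu_Y$. So the successor describes the same metric at the scale $\lambda s$.

\begin{prop}\label{prop:step}
There are $\Lambda\geq\Lambda_0$ and $\epsilon_0>0$ such that for each $\epsilon\in(0,\epsilon_0]$ there is a $\delta>0$ with the following property. Suppose that $(s,g)$ is admissible, $s>\delta^{-1}$, and that on $Y\cap B_1$ the triple $(s,g,\phi)$ satisfies
\[ \Ric(\omega)\geq-\omega,\qquad\Big|\log\frac{\omega^n}{\mu_Y}\Big|\leq\delta,\qquad\tr_\omega\omega_E\leq\Lambda,\qquad|\phi-r^2|\leq\epsilon. \]
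Then $|W|\leq C\epsilon$, and $Y'\cap B_1\subset Y\cap B_{1/2}$ as subsets of $X$. On $Y'\cap B_1$ the successor satisfies
\[ \tr_{\omega'}\omega_E\leq\Lambda,\qquad|\phi'-r^2|\leq\epsilon/2, \]
where now $\omega_E$ and $r$ are pulled back by $\iota'$.
\end{prop}
\begin{proof}
Since $\mu_Y(B_1)$ is bounded, $P$ and $W$ are $O(\epsilon)$. For small $\epsilon_0$ this gives the inclusion, and it shows that $W$ is not truncated.

Let $t=\tr_\omega\omega_E$. By the Chern-Lu inequality $\Delta_\omega\log(1+t)\geq-1$. For any $\rho<1$, repeated integration by parts against cutoff functions on $\C^N$ gives
\[ \int_{Y\cap B_\rho}\omega_E\wedge\omega^{n-1}\leq C_\rho\sum_{l=0}^{n-1}\int_{\overline X}\beta^l\wedge\omega_{FS}^{n-l}, \]
because $\phi$ is bounded. The right hand side is independent of $(s,g)$. Also $\mu_Y(B_1\setminus B_\rho)$ is small if $\rho$ is close to $1$ and $s$ is large, by Lemma~\ref{lem:convergence} and Proposition~\ref{prop:ABP}(1). So we can make the measure of $\{\log(1+t)>M_0\}\cap B_1$ as small as we like, by choosing $M_0$ large independently of $\Lambda$. Apply Lemma~\ref{lem:nonconc} to $\log(1+t)-M_0$, with $M=\log(1+\Lambda)\geq1$. For small $\epsilon_0$ we get
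\[ \log(1+t)\leq M_0+\tfrac12\log(1+\Lambda)\quad\text{on }Y\cap B_{1/2}. \]
Passing to the successor multiplies $t$ by at most a constant depending on $\lambda$. So the bound for the trace is preserved if $\Lambda$ is large enough. We fix such a $\Lambda$, and decrease $\epsilon_0$ so that Lemma~\ref{lem:flat} holds.

Now fix $\epsilon\leq\epsilon_0$, and suppose that the bound for $\phi'-r^2$ fails along a sequence with $\delta_j\to0$. By Lemma~\ref{lem:limit} we can assume that $\phi_j\to\phi$, where $\phi$ satisfies the hypotheses of Lemma~\ref{lem:flat}. By Proposition~\ref{prop:ABP}(1), the pairs $(P_j,W_j)$ converge to the pair $(P,W)$ of $\phi$. Write $\widetilde r=r\circ e^W$ and $U=\{\widetilde r<2\lambda\}\subset B_{3\lambda}$. On $\Creg\cap U$ we have
\[ \Re P+\lambda^2\chi(\widetilde r/\lambda)-\lambda^2\epsilon/4\leq\phi\leq\Re P+\widetilde r^2+\lambda^2\epsilon/4. \]
Near $\partial U$ we have $\lambda^2\chi(\widetilde r/\lambda)\leq\widetilde r^2-\lambda^2$. On the other hand $\phi_j\geq\Re P+\widetilde r^2-C\epsilon-o(1)$ on $Y_j\cap U$, by \eqref{eq:gauge}. So if $C\epsilon_0<\lambda^2$, then both parts of Lemma~\ref{lem:limit} apply on $U$, and the displayed inequalities hold for $\phi_j$ up to $o(1)$ on compact subsets of $U$. This gives $|\phi_j'-r^2|\leq\epsilon/4+o(1)$ on $Y_j'\cap B_1$, which is a contradiction.
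\end{proof}

\subsection{Choosing the automorphism.}
Let $s_i=\lambda^{-i}$. Let $\delta$ be given by Proposition~\ref{prop:step} for $\epsilon=\epsilon_0$, and fix $i_0\geq1$ with $s_{i_0}>\delta^{-1}$. We can iterate the proposition only while the pairs $(s,g)$ remain admissible. The next result shows that this can be arranged all the way down to the scale $s_{i_0}$.

\begin{prop}\label{prop:shoot}
Let $3\eta\leq\min(\epsilon_0,\delta)$. For all sufficiently large $J$ there are triples $(s_i,g_i,\phi_i)$ for $i_0\leq i\leq J$, such that the one with $i=J$ is given by Proposition~\ref{prop:outer}, each of the others is the successor of the one with index $i+1$, and all the $(s_i,g_i)$ are admissible. On $Y_i\cap B_1$ they satisfy
\begin{equation}\label{eq:allscales}
|\phi_i-r^2|\leq\epsilon_0,\qquad\tr_{\omega_i}\omega_E\leq\Lambda.
\end{equation}
\end{prop}
\begin{proof}
The quotient $K\backslash G$ is a simply connected symmetric space of non-positive curvature, and $S\mapsto Ke^S$ identifies it with $\mathfrak p$. Its distance function satisfies $d(Ke^Wg,Kg)=|W|$ and $\log|g|\leq d(Kg,K)$.

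Let $D\subset\mathfrak p$ be the closed ball of radius $\theta(J-i_0+1)$. For $S\in D$ the pair $(s_J,e^S)$ is admissible, since $s_i^a=e^{\theta i}$. Starting from the triple of Proposition~\ref{prop:outer} with $g_J=e^S$, take successors until we reach the index $i_0$. This defines a continuous map
\[ D\to K\backslash G,\qquad S\mapsto Kg_{i_0},\qquad\text{with }d(Kg_{i_0},Ke^S)\leq\theta(J-i_0). \]
For $S\in\partial D$ the geodesic from $Ke^S$ to $Kg_{i_0}$ therefore misses the base point $K$. So our map has degree one with respect to the base point, and there is an $S\in D$ for which $g_{i_0}\in K$. For this $S$ we have $\log|g_i|\leq\theta(i-i_0)$, so every $(s_i,g_i)$ is admissible. The estimates \eqref{eq:allscales} now follow from Proposition~\ref{prop:step} by downward induction, since the hypotheses on the Ricci curvature and on the volume form pass to successors.
\end{proof}

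\subsection{The limit metric.}
We apply Proposition~\ref{prop:shoot} to a sequence $\eta\to0$. For each $\eta$ we take $J$ so large that $J\to\infty$, and that the pullback of $u$ is eventually constant on any given compact subset of $X$. This is possible because $\Vert\sigma_{1/s}g\Vert\leq s^{a-\min w_k}$ for admissible $(s,g)$. For the same reason any compact subset of $X$ lies in $Y_i\cap B_{1/2}$ for all large $i$, independently of $J$. Write
\[ \omega^{(J)}=s_J^2\omega_J=s_i^2\omega_i=\beta+\ddbar(s_i^2\phi_i). \]

Fix a compact subset of $X$, and such an index $i$. By \eqref{eq:allscales}, geodesic balls of a fixed radius for $\omega^{(J)}$ centered in this set are relatively compact in $Y_i\cap B_1$, and $\phi_i$ is bounded on them. Since $\beta$ has bounded curvature, for a large constant $A$ the Chern-Lu inequality shows that $v=\log\tr_{\omega^{(J)}}\beta-As_i^2\phi_i$ satisfies
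\[ \Delta_{\omega^{(J)}}v\geq ce^v-C \]
on these balls, with $c,C>0$ independent of $J$. Under a lower bound for the Ricci curvature, such an inequality bounds $v$ at the center of the ball, by the local maximum principle of Cheng-Yau~\cite{CY75}. So $\omega^{(J)}$ is locally uniformly equivalent to $\beta$.

The logarithm of the ratio of $(\omega^{(J)})^n$ to the volume form of $\Omega_X$ is $\phi_J-u$. On compact sets this tends to zero uniformly, and $\ddbar(\phi_J-u)=s_J^{-2}(\omega^{(J)}-\beta)$. So it is bounded in $C^{1,\alpha}$, and \cite{Wa12} together with the Schauder estimates bounds all derivatives of $\omega^{(J)}$. Along a subsequence, $\omega^{(J)}$ converges smoothly on compact sets to a K\"ahler metric $\omega\in[\beta]$ with
\[ \omega^n=(\sqrt{-1})^{n^2}\Omega_X\wedge\overline{\Omega}_X. \]
We can assume that for each $i\geq i_0$ the $g_i$ and $\phi_i$ converge as well, and we keep the same notation for the limits. They form an infinite chain of admissible triples describing $\omega$, each the successor of the next, and they satisfy \eqref{eq:allscales}.

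Let $\epsilon_i=\sup_{Y_i\cap B_1}|\phi_i-r^2|$ for $i\geq i_0$. Since now $\omega_i^n=\mu_{Y_i}$, Proposition~\ref{prop:step} applies with any $\epsilon\leq\epsilon_0$ once $i$ is large. So if $\epsilon_i\leq\epsilon$ for all large $i$, then $\epsilon_i\leq\epsilon/2$ for all large $i$. It follows that
\begin{equation}\label{eq:small}
\epsilon_i\to0,\qquad g_{i-1}g_i^{-1}\to1,\qquad|g_i|=s_i^{o(1)}.
\end{equation}

Fix $o\in X$. By \eqref{eq:allscales} a path from $Y_i\cap B_{1/2}$ to the complement of $Y_i\cap B_1$ has length at least $cs_i$. So $B_\omega(o,cs_i)\subset Y_i\cap B_1$ for large $i$, and $\omega$ is complete.

Next choose $x\in\Creg\cap B_1$, and $x_i\in X$ with $\iota_i(x_i)\to x$. By \eqref{eq:small} we have $\iota_i(x_{i-1})\to\sigma_\lambda x$. Near the radial segment from $\sigma_\lambda x$ to $x$, the metrics $\omega_i=s_i^{-2}\omega$ are uniformly equivalent to $\omega_E$. So $d_\omega(x_{i-1},x_i)\leq Cs_i$, and summing we get $d_\omega(o,x_i)\leq Cs_i$. Thus $B_\omega(o,Cs_i)$ contains the graph over a fixed neighborhood of $x$, which has volume at least $cs_i^{2n}$. Hence $\omega$ has Euclidean volume growth. The same two inclusions prove \eqref{eq:growth}. Indeed, by \eqref{eq:small} we can apply Lemma~\ref{lem:convergence}(3) to any $f$, and so the supremum of $|f|$ is $s_i^{\deg f+o(1)}$ both on this graph and on $Y_i\cap B_1$.

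Finally we identify the tangent cones at infinity. By Cheeger-Colding~\cite{CC97} they are metric cones, so it is enough to consider a pointed limit $Z$ of a subsequence of $(X,\omega_i,o)$. By \cite{CC97, CC00} the regular set $\mathcal R\subset Z$ is a connected open K\"ahler manifold on which the convergence is smooth, and $Z$ is the completion of $\mathcal R$ in its length metric.

Using the indices $i+k$ for fixed $k$, together with \eqref{eq:small}, we see that on every bounded subset of $\C^N$ the traces $\tr_{\omega_i}\omega_E$ are bounded. We also see that along a subsequence $\omega_i$ has potentials converging to $r^2$ on $\cC^\circ$, so that $\omega_i\to\omega_\cC$ smoothly there. We can therefore assume that the $\iota_i$ converge to a locally Lipschitz map $\iota_\infty:Z\to\cC$, holomorphic on $\mathcal R$. It restricts to an isomorphism of K\"ahler manifolds from $\iota_\infty^{-1}(\cC^\circ)\subset\mathcal R$ to $\cC^\circ$. The complement of this set in $\mathcal R$ is the proper analytic subset $\{h\circ\iota_\infty=0\}$. Removing a proper analytic subset from a K\"ahler manifold does not change its completion. So $Z$ is the completion of $(\cC^\circ,\omega_\cC)$, which is the completion of $(\Creg,\omega_\cC)$. This finishes the proof of Theorem~\ref{thm:main}.

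\section{Some applications}\label{sec:examples}
The proof used only the conclusion of Theorem~\ref{thm:cone}. So any Ricci-flat cone metric can serve as input, whether it is explicit or found by checking K-stability.

\bigskip
\noindent{\bf Complements of singular divisors}\\
For smooth $D$ the following is the theorem of Tian-Yau~\cite{TY91}.

\begin{thm}
Let $M$ be a Fano manifold, and let $D\subset M$ be a normal prime divisor with $-K_M\sim\alpha D$ for an integer $\alpha\geq2$. If $D$ is a K-polystable Fano variety, then $M\setminus D$ admits a complete Ricci-flat K\"ahler metric with Euclidean volume growth.
\end{thm}
\begin{proof}
The variety $X=M\setminus D$ is affine, with trivial canonical bundle. Define the degree of a function to be $n/(\alpha-1)$ times the order of its pole along $D$. By Kodaira vanishing the graded ring is $\bigoplus_kH^0(D,kD|_D)$. Since $-K_D\sim(\alpha-1)D|_D$, this defines a Fano cone. By Liu-Xu-Zhuang~\cite{LXZ22} a K-polystable Fano variety has a K\"ahler-Einstein metric with bounded potentials, and the Calabi ansatz turns it into a function $r$ as in Theorem~\ref{thm:cone}.
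\end{proof}

\bigskip
\noindent{\bf Crepant resolutions}\\
A projective crepant resolution of $\cC$ has the cone at infinity $\cC$, with the degree given by the grading. Berman~\cite{Be23}, extending Futaki-Ono-Wang~\cite{FOW09}, showed that every Gorenstein affine toric variety with a fixed point has a Ricci-flat cone metric, for a suitable grading. So we obtain the following.

\begin{thm}
Every projective crepant resolution of a K-polystable Fano cone carries a complete Ricci-flat K\"ahler metric with Euclidean volume growth in each ample class. In particular this holds for every projective crepant resolution of a Gorenstein affine toric variety with a fixed point.
\end{thm}

\bigskip
\noindent{\bf Complete intersections and Euclidean space}\\
The next result extends the constructions in \cite{Li19, CR21, Sz19}, where $V$ is a hypersurface with an isolated singularity.

\begin{thm}
Let $V=\{f_1=\ldots=f_k=0\}\subset\C^m$ be a singular K-polystable Fano cone of codimension $k$, where the $f_j$ are weighted homogeneous.
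\begin{enumerate}
\item If $\deg p_j<\deg f_j$ for all $j$, and $X=\{f_1=p_1,\ldots,f_k=p_k\}$ is smooth, then $X$ has a complete Ricci-flat K\"ahler metric with tangent cone $V$ at infinity.
\item If $\deg f_j>1$ for all $j$, then $\C^m$ has a complete Ricci-flat K\"ahler metric with tangent cone $\C^k\times V$ at infinity.
\end{enumerate}
\end{thm}
\begin{proof}
The $f_j$ form a regular sequence, so they generate the ideal of top degree parts of the equations of $X$. The canonical bundle of $X$ is trivial by adjunction. This gives (1). For (2), apply the same argument to the product cone $\C^k\times V$, taking the $p_j$ to be the coordinates on $\C^k$, which have degree one. Then $X$ is a graph over $\C^m$.
\end{proof}

For example $V=\{x_1\cdots x_p=y_1\cdots y_q\}$ is toric for all $p,q\geq2$, and its equation has degree $p+q-1$. Its singularities are not isolated unless $p=q=2$. We get complete Calabi-Yau metrics on $\{x_1\cdots x_p-y_1\cdots y_q=1\}$ and on $\C^{p+q}$, with tangent cones $V$ and $\C\times V$.

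\section{Uniform estimates near the singular set}\label{sec:uniform}

\subsection*{Proof of Proposition~\ref{prop:max}.}
First let $\phi$ be psh, not necessarily continuous. It is constant on the fibers of $\iota$, and so it descends to the normal variety $Y\cap U$. Points of $Q_0\setminus\cC$ have neighborhoods that miss $Y$ for large $s$. Given $x\in Q_0\cap\cC$, choose an affine subspace $L$ of codimension $n-1$ through $x$ that meets $\cC\cap\{h=0\}$ in a finite set. Choose a closed Euclidean ball in $U$ about $x$ whose boundary $S$ misses this finite set, and a compact neighborhood $Q_x\subset U\setminus\{h=0\}$ of $\cC\cap L\cap S$.

For $y\in Y$ close to $x$, let $L_y$ be the translate of $L$ through $y$. Then $Y\cap L_y$ has positive dimension at $y$, so $\phi(y)$ is at most the supremum of $\phi$ on $Y\cap L_y\cap S$. This last set lies in $Q_x$ if $y$ is close enough to $x$ and $s$ is large. Covering $Q_0$ by finitely many such neighborhoods gives the result for psh functions, with no error term.

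In general $\widetilde\phi=\phi+s^{-2}b$ is psh. On $Y\cap U$ we have $|\pi|\leq s^C$, so $\widetilde\phi\leq\phi+Cs^{-2}\log s$. For the opposite comparison let $x\in Y\cap Q_0$. Note that $(1+|\pi|^2)^{-1/2}$ is a Lipschitz function on $\overline X$ that vanishes on $\overline X\setminus X$, and that $|d\pi|_\beta\leq C(1+|\pi|^2)$. So for a fixed large $k$, the ball $D$ of radius $s^{-k}$ about $x$, in one of finitely many charts of $\overline X$, lies in $X$, and the diameter of $\iota(D)$ tends to zero as $s\to\infty$.

In these charts $b$ is the sum of a smooth function and a combination of logarithms of moduli of meromorphic functions. Its average over $D$ is therefore at least $-C\log s$. By the mean value inequality,
\[ \phi(x)\leq\frac1{|D|}\int_D\phi+Cs^{-2}\leq\sup_D\widetilde\phi+Cs^{-2}\log s. \]
We now apply the first part to $\widetilde\phi$ and a compact neighborhood of $Q_0$ in $U$. \qed

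\subsection*{Proof of Proposition~\ref{prop:ABP}.}
We can assume that $h$ vanishes on $\cC\setminus\Creg$. Choose $I$ such that $J_\cC=dz_I/\Omega$ is not identically zero. Let $p:\C^N\to\C^n$ be the corresponding coordinate projection, and let $J_Y=dz_I/\Omega_Y$. By Lemma~\ref{lem:convergence} we can view the $J_Y$ as polynomials converging to $J_\cC$. The main point is that for some $c>0$
\begin{equation}\label{eq:Lp}
\int_{Y\cap U}|hJ_Y|^{-2c}\,d\mu_Y\leq C.
\end{equation}
For $Y=\cC$ this holds because $\cC$ is log terminal. For one-parameter families, bounds of this kind are proved by Di Nezza-Guedj-Guenancia~\cite{DGG23}. Our $Y$ vary in a larger family, and we argue directly, using cutoff functions in the manner of Donaldson-Sun~\cite{DS14}.

We use H\"ormander's estimate in the following form; see \cite[Chapter VIII]{De}. Let $\mu$ be the volume form of a nowhere vanishing holomorphic $n$-form on a Stein manifold, let $\vartheta$ be smooth and strictly psh, and let $f$ be smooth. Then there is a holomorphic function $F$ with
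\begin{equation}\label{eq:Hormander}
\int|f-F|^2e^{-\vartheta}\,d\mu\leq\int|\dbar f|^2_{\ddbar\vartheta}\,e^{-\vartheta}\,d\mu .
\end{equation}

Take a Euclidean ball $U'\Supset U$, and scale $h$ so that $\rho=\log|hJ_Y|^2\leq-1$ on $U'$. Where $J_Y\neq0$ the map $\iota$ is an immersion with connected fibers, so $Y\cap U'\cap\{hJ_Y\neq0\}$ is a Stein manifold. On it we use the weight
\[ \vartheta=c\rho-\log(-\rho)+|z|^2,\qquad\ddbar\vartheta\geq\rho^{-2}\sqrt{-1}\partial\rho\wedge\dbar\rho. \]
Here $c$ is so small that the corresponding $e^{-\vartheta}$ is integrable on $\cC\cap\overline{U'}$. Let $f=\zeta(-\rho/L)$, where $\zeta$ is a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $|\dbar f|_{\ddbar\vartheta}\leq C$ independently of $L$, and $\dbar f$ is supported where $L\leq-\rho\leq2L$. On this region $Y$ converges smoothly to $\cC$. So the right hand side of \eqref{eq:Hormander} is as small as we like, if we take first $L$ and then $s$ large.

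The resulting function $F$ is square integrable, so it extends holomorphically to $Y\cap U'$. Let $Q$ be given by Proposition~\ref{prop:max} for $\overline U\subset U'$ and the polynomial $hJ_\cC$. For large $L$ we have $f=1$ near $Y\cap Q$, so $|F-1|$ is small on $Y\cap Q$ by the mean value inequality. Hence $|F-1|\leq\frac12$ on $Y\cap U$. Therefore
\[ \int_{Y\cap U}e^{-\vartheta}\,d\mu_Y\leq4\int_{Y\cap U'}|F|^2e^{-\vartheta}\,d\mu_Y\leq C, \]
which proves \eqref{eq:Lp}. Since $J_Y$ is bounded on $U$, this gives (1).

For (2), let $\varrho$ be the density of $p_*(1_E\mu_Y)$ on $\C^n$. Up to a constant it is the sum of $1_E|J_Y|^{-2}$ over the fiber of $p$. Almost every fiber has a bounded number of points, because $Y$ is $\cC$ or a linear image of $X_0$. So by \eqref{eq:Lp},
\[ \int_{\C^n}\varrho^{1+c/2}\leq C\int_E|J_Y|^{-c}\,d\mu_Y\leq C\mu_Y(E)^{1/2}. \]
Suppose that $p(U)\subset\{|y|<R\}$. By Ko\l odziej~\cite{Ko05} there is a continuous psh function $w_0$ on $\{|y|\leq4R\}$, with zero boundary values and Monge-Amp\`ere density $\varrho$, such that
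\[ m=\sup|w_0|\leq C\Vert\varrho\Vert_{L^{1+c/2}}^{1/n}\leq C\mu_Y(E)^\gamma. \]
The function $\max(w_0+m,\ m\log_2(|y|/R))$ equals $w_0+m$ for $|y|\leq R$, and equals the second term for $|y|\geq2R$. So it extends to a psh function on $\C^n$, and we let $w$ be its pullback by $p$.

For (3) we use this function as a barrier, in the spirit of the auxiliary equations of Guo-Phong-Tong~\cite{GPT23}. Apply (2) to the open set $E=\{v>0\}$. The arithmetic-geometric mean inequality holds for bounded psh functions, see \cite{Ko05}, so $\Delta_\omega w\geq n\Lambda^{-1/n}$ on $E$ in the sense of distributions. Then $v+\Lambda^{1/n}w+\tau\log|h|$ is subharmonic on $E$ for $\tau>0$. When $Y=\cC$ it tends to $-\infty$ along the singular set. Applying the maximum principle and letting $\tau\to0$, we get $v\leq\Lambda^{1/n}\sup_Uw$. \qed

\begin{remark}\label{rem:continuous}
The case $Y=\cC$ of Proposition~\ref{prop:ABP} does not involve $r$, and it implies that $r$ is continuous. Indeed, let $\psi_k$ be smooth psh functions on $\C^N$ that decrease to $\chi(r)$ on $\cC$. Since $\chi$ grows logarithmically, for large $k$ we have $\psi_k<r^2$ on $\cC$ near the boundary of a large Euclidean ball. For $\eta>0$ the measure of $\{\psi_k>r^2+\eta\}$ in this ball tends to zero. So part (3), applied with $\omega_\cC$, gives $\psi_k\leq r^2+2\eta$ there for large $k$. As $\psi_k\geq r^2$ where $r\leq1$, the upper semicontinuous function $r$ is also lower semicontinuous at such points, and so everywhere by homogeneity.
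\end{remark}

\section{Harmonic functions on the cone}\label{sec:harmonic}
In this section we prove Proposition~\ref{prop:harmonic}. Harmonic functions of at most quadratic growth were described by Conlon-Hein~\cite{CH13} and Hein-Sun~\cite{HS17} for cones with smooth link, and by Chiu~\cite{Ch24} for cones that arise as limits of smooth metrics. We do not know in advance that $\cC$ is such a limit, so we give a proof based on \eqref{eq:Hormander}.

Let $h$ be a polynomial that vanishes on $\cC\setminus\Creg$ but not on $\cC$, scaled so that $\rho=\log|h|^2<0$ on a given bounded set. Since $\omega_\cC$ has a bounded potential, integration by parts and the Chern-Levine-Nirenberg inequality show that $\max(\rho,-2L)$ has Dirichlet energy $O(L)$ on compact sets. So the cutoff functions $\zeta(-\rho/L)$ of Section~\ref{sec:uniform} have energy $O(1/L)$. Using them in Caccioppoli's inequality, we find that a bounded harmonic function $v$ on $\Creg\cap B_1$ has finite energy on $B_t$ for $t<1$. They also show that on $B_t$ it is a limit in $W^{1,2}$ of functions vanishing near the singular set.

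The metric $\omega_\cC$ is a Riemannian cone over $\Sigma=\Creg\cap\{r=1\}$. Let $\Delta_\Sigma\geq0$ be the Friedrichs Laplacian of the link, and let
\[ \mathcal A=\sqrt{(n-1)^2+\Delta_\Sigma}-(n-1). \]
By the previous paragraph we can separate variables. On each bounded spectral subspace of $\Delta_\Sigma$ the equation for $v$ is an ordinary differential equation in $r$, and boundedness excludes the negative exponents. So $v(r,\cdot)=r^{\mathcal A}v_1$ for some $v_1\in L^2(\Sigma)$. In particular homogeneous polynomials on $\cC$ of degree $d$ are eigenfunctions of $\mathcal A$ with eigenvalue $d$, and the $W(r^2)$ are eigenfunctions with eigenvalue $2$.

\begin{lem}\label{lem:low}
The spectral subspace of $\mathcal A$ for the interval $[0,2]$ is the restriction of $\mathcal H\otimes\C$ to $\Sigma$.
\end{lem}
\begin{proof}
Let $u_1$ lie in this subspace, and let $u=r^{\mathcal A}u_1$. This is harmonic on $\Creg$, and it is a limit of compactly supported functions in $W^{1,2}$ of the measure $d\nu=e^{-r^2}d\mu$. Let $\xi=\sum w_kz_k\partial_{z_k}$, which is the $(1,0)$-gradient of $r^2$, so that $\xi+\overline\xi=r\partial_r$. The torus $T$ commutes with $\mathcal A$, so we can assume that $u$ transforms by a character. Then $(\xi-\overline\xi)u=qu$ for a real number $q$. Conjugating if necessary, we can assume that $q\geq0$.

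Holomorphic functions in $L^2(\nu)$ on the Stein manifold $\cC\setminus\{h=0\}$ extend to $\cC$, by normality. The projection of $u$ to these functions has the same character as $u$, so it is a polynomial of degree $q$, and it vanishes if $q>2$. Subtracting it, we can assume that $u$ is orthogonal to all holomorphic functions. Then \eqref{eq:Hormander} with $\vartheta=r^2$, followed by an integration by parts, gives
\begin{equation}\label{eq:gap}
\int|u|^2d\nu\leq\int|\dbar u|^2d\nu=\int(\overline\xi u)\,\overline u\,d\nu=\frac12\int\big((\mathcal A-q)u\big)\,\overline u\,d\nu\leq\int|u|^2d\nu.
\end{equation}
So if $u\neq0$, then $q=0$ and $\mathcal Au_1=2u_1$. Thus $u$ is $T$-invariant and homogeneous of degree two, and we can assume that it is real.

We claim that the $(1,0)$-gradient $V$ of $u$ is holomorphic. Let $k$ be a smooth real function with compact support in $\cC\setminus\{h=0\}$, and apply \eqref{eq:Hormander} to $u$ with the weight $r^2+tk$, for small $t$. The projection of $u$ to the holomorphic functions is now $O(t)$, and by \eqref{eq:gap} equality holds at $t=0$. Differentiating in $t$ we get
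\begin{equation}\label{eq:variation}
\int\big(k_{i\bar j}V^i\overline{V^j}+k|\dbar u|^2-ku^2\big)\,d\nu=0.
\end{equation}
The divergence of $V$ with respect to $\nu$ is $\Delta u-\overline\xi u=-u$. Since $\omega_\cC$ is Ricci-flat with potential $r^2$, we also have
\[ \mathrm{div}_\nu(\nabla_{\bar j}V)=\nabla_{\bar j}(\mathrm{div}_\nu V)+u_{\bar j}=0. \]
Integrating by parts twice, we obtain
\[ \int k_{i\bar j}V^i\overline{V^j}\,d\nu=\int k\big(|\dbar V|^2+u^2-|\dbar u|^2\big)\,d\nu. \]
So \eqref{eq:variation} says that $\int k|\dbar V|^2d\nu=0$ for all $k$, which proves the claim.

By normality $V$ defines a derivation of $\cO(\cC)$, and it preserves the grading. We have $V(r^2)=\overline\xi u=u$. This is real, so $\mathrm{Im}\,V$ preserves $r$. Since $\Delta u=0$, the field $V$ also preserves $\Omega$. Hence $\mathrm{Im}\,V\in\mathrm{Lie}(K)$, and $u=W(r^2)$ with $W=\Re V\in\mathfrak p$.
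\end{proof}

\subsection*{Proof of Proposition~\ref{prop:harmonic}.}
By Lemma~\ref{lem:low}, $v'=v-\Pi_0v$ is the part of $v$ with spectrum in $(2,\infty)$. It is bounded by a fixed constant. Let
\[ N(\rho)=\rho^{-n-2}\Vert v'\Vert_{L^2(\cC\cap B_\rho)},\qquad m(\rho)=\rho^{-2}\sup_{\Creg\cap B_\rho}|v'|. \]
By the spectral theorem $N(\rho)$ decreases to zero as $\rho\to0$. The harmonic functions with $|v|\leq1$ form a compact subset of $L^2(\cC\cap B_1)$, by interior estimates and dominated convergence. So by Dini's theorem $N(\rho)\to0$ uniformly in $v$.

Now apply Lemma~\ref{lem:nonconc}, with $Y=\cC$, $\phi=r^2$ and $\epsilon\to0$, to the functions $\pm v'-m(1)/16$. If $N(1)\leq c\,m(1)$ for a small constant $c$, then the sets where they are positive have small measure, and we get $|v'|\leq m(1)/8$ on $B_{1/2}$. Otherwise $m(1)\leq N(1)/c$. The same applies to every dilate of $v'$, and so
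\[ m(\rho/2)\leq\tfrac12m(\rho)+CN(\rho)\quad\text{for all }\rho\leq1. \]
Iterating this inequality shows that $m(\rho)\to0$ uniformly in $v$. \qed

\end{document}
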